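\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Lb}{\underline L}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}

\title{Nonuniqueness of maximal globally hyperbolic developments for the 2D and 3D
compressible Euler equations with small data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that smooth initial data need not determine a unique maximal globally hyperbolic
development of the compressible Euler equations, however close they are to a gas at rest.
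In two and three dimensions, and for every adiabatic exponent $1\le\gamma<3$, we construct
smooth, compactly supported, radial perturbations of the state of rest which tend to zero
in every Sobolev space and each of which has a continuum of maximal developments.
Nonuniqueness persists for an open set of data without symmetry: two smooth developments
contain the same point of spacetime, with density greater than $3$ in one and less than $2$
in the other. The main step is the construction of a global, shock-free, expanding radial
wave of large amplitude. It rests on an invariant region for two gradient variables and on
estimates of all orders for the inverse foliation density.
\end{abstract}

\noindent{\bf Keywords:} Compressible Euler equations, maximal globally hyperbolic
development, nonuniqueness, inverse foliation density, shock-free compression

\tableofcontents

\section{Introduction}

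\subsection{Main result}

Consider the isentropic Euler equations with pressure $\rho^\gamma/\gamma$,
\begin{equation}\label{euler}
\p_t\rho+\operatorname{div}(\rho v)=0,\qquad
\p_tv+v\cdot\nabla v+\rho^{\gamma-2}\nabla\rho=0,\qquad x\in\R^d .
\end{equation}
The sound speed is $c=\rho^{(\gamma-1)/2}$. The initial data are taken in
\[
\mathcal X=\big\{(\rho_0,v_0):\ \inf\rho_0>0,\ \ (\rho_0-1,v_0)\in H^k(\R^d)
\text{ for all }k\big\}.
\]
A smooth solution can be continued beyond its first singular time in places which sound
from the singularity has not reached. This leads to the following standard notion.

\begin{definition}\label{def}
Let $(\rho,v)$, with $\rho>0$, be a smooth solution of \eqref{euler} on a relatively open
set $\mathcal D\subset[0,\infty)\times\R^d$. A locally Lipschitz curve $(t,x(t))$ in
$\mathcal D$ is \emph{causal} if $|\dot x-v|\le c$ almost everywhere. We call
$(\mathcal D,\rho,v)$ a (future globally hyperbolic) \emph{development} of
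$(\rho_0,v_0)$ if $\mathcal D$ contains $\{t=0\}$, the data are attained there, and every
causal curve which cannot be prolonged to the past in $\mathcal D$ reaches $t=0$. A
development is \emph{maximal} if it is not the restriction of a strictly larger one.
\end{definition}

Every point of a development receives all of its signals from the initial data. One may
therefore hope that the data single out one maximal development, which would then be
\emph{the} classical solution. We prove that this fails in every Sobolev neighborhood of
the state of rest. A datum is called radial if $\rho_0=\rho_0(|x|)$ and
$v_0=u_0(|x|)x/|x|$; such data are irrotational.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and $1\le\gamma<3$. There are radial data $(\rho_n,v_n)\in\mathcal X$
with $(\rho_n-1,v_n)\in C_c^\infty(\R^d)$ and
\begin{equation}\label{small}
\lim_{n\to\infty}\|(\rho_n-1,v_n)\|_{H^k(\R^d)}=0\qquad\text{for every }k,
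\end{equation}
such that the following holds for each $n$.
\begin{itemize}
\item[(i)] There are a point $q_n$ and an $H^3$ neighborhood of $(\rho_n,v_n)$ in
$\mathcal X$ such that every datum in this neighborhood has two maximal developments
containing $q_n$, one with $\rho(q_n)>3$ and the other with $\rho(q_n)<2$.
\item[(ii)] The datum $(\rho_n,v_n)$ has a maximal development which is not rotationally
symmetric. Its rotations form a continuum of distinct maximal developments.
\end{itemize}
\end{theorem}

\begin{remark}
For the vacuum Einstein equations the maximal development is unique up to isometry
\cite{CBG}. On a fixed background, different parts of a solution may compete for the same
region of spacetime. Eperon, Reall and Sbierski \cite{ERS} showed that this destroys
uniqueness for certain large data for the Born--Infeld scalar in $1+1$ dimensions. They
also proved uniqueness for equations which admit a vector field that is timelike for
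every solution. Their paper is the closest predecessor of Theorem \ref{main}, and the
mechanism of overlapping domains is theirs.

For compressible fluids, portions of maximal developments near a shock were described by
Christodoulou \cite{Ch}, Christodoulou and Miao \cite{CM}, Abbrescia and Speck
\cite{AS1,AS2}, and Shkoller and Vicol \cite{SV}. Uniqueness is a global question which
these descriptions do not decide; see the discussions in \cite{AS1,AS3}. It was proved
in \cite{ABSS} for a shock-forming solution of a model equation in $1+1$ dimensions. We
know of no earlier example of nonuniqueness with small data.
\end{remark}

\begin{remark}
The phenomenon in Theorem \ref{main} is multidimensional. If $d=1$, the Riemann invariants
of any development keep their initial ranges. For data uniformly close to rest, $\p_t$ is
then timelike in every development, as in the uniqueness theorem of \cite{ERS}.

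The supports of our data grow without bound as $n\to\infty$. Thus there is no conflict
with shock formation results such as \cite{Ch,CM,KWYY}, in which the size of the support
is fixed before the data are taken small.
\end{remark}

\begin{remark}
Both solutions in (i) are $C^\infty$ and free of vacuum, and the nearby data may have
vorticity. The point $q_n$ does not lie before the first singular time, since smooth
solutions on a time slab are unique. The range $1\le\gamma<3$ contains the isothermal
gas, the physical polytropic gases and the shallow water equations. Our proof does not
cover $\gamma\ge3$.
\end{remark}

\subsection{Sketch of the proof}

For large data the mechanism is elementary. Take $d=1$, $\rho_0=1$, $v_0=2$ for $x<-1$
and $v_0=-2$ for $x>1$. The left state is determined in $\{x<t-1\}$ and the right state in
$\{x>1-t\}$. Either set, together with a thin time slab, is a development, and the two
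sets overlap for $t>1$. The difficulty is to produce such a supersonic collision from small
data, with no singularity in the causal past of either state.

We use a converging wave which steepens and focuses at the same time, and we construct
its time reversal.

\medskip
$\bullet$ We first find a small analytic flow near $x=0$ which expands slowly for all
$t\ge1/2$. Its polynomial decay is what makes \emph{all} Sobolev norms in \eqref{small}
tend to zero.

$\bullet$ We continue this flow outward, with the mass as the evolution variable, and
insert a steep rise of the velocity at time $1$. With $w,z$ the Riemann invariants and $u$
the radial velocity, the inequalities
\[
w_r>u/r>z_r
\]
propagate in this direction. They give a global smooth solution of large amplitude inside
an outgoing sound cone.

$\bullet$ The amplitude decays like $t^{-(d-1)/2}$, while the inverse foliation density
$\mu$ grows. At time $T$ the squared $L^2$ norm is $O(\tau)$, where
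$\tau\sim\int_1^Tt^{-(d-1)/2}dt\to\infty$, and the flow varies on no scale shorter than
$\tau^{4/7}$. After a dilation, every $H^k$ norm is $O(\tau^{1/2-2d/7})$.

$\bullet$ When time is reversed, the steep rise becomes a supersonic collision between an
incoming shell and the almost quiescent gas inside it.

\medskip
Obtaining a shock-free spherical compression by reversing a rarefaction is a classical
idea; see \cite{ZS,Bau}. The exchange of space and time is familiar from control theory
\cite{Li}. Riccati equations for gradient variables, with a power of the density as
integrating factor, go back to Lax \cite{Lax}, and related variables for radial flows
appear in \cite{CCW}. The inverse foliation density is taken from \cite{Ch}. Global
rarefactive solutions of small amplitude in three dimensions were constructed by Yu
\cite{Yu}.

Section \ref{s2} contains two facts on developments and the transport equations.
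Sections \ref{s3} and \ref{s4} construct the expanding flow, and Section \ref{s5}
estimates it at late times. Theorem \ref{main} is proved in Section \ref{s6}.

\subsection{Notation}

We set
\[
m=d-1,\quad \alpha=\frac{\gamma-1}2\in[0,1),\quad \kappa=\frac{1+\alpha}2,\quad
\kappa'=\frac{1-\alpha}2,\quad \beta=\frac34+\frac m2,\quad
\ell=\int_1^\rho s^{\alpha-1}ds .
\]
Then $c=1+\alpha\ell$, and \eqref{euler} is a symmetric hyperbolic system for
$V=(\ell,v)$:
\begin{equation}\label{sym}
\p_t\ell+v\cdot\nabla\ell+c\operatorname{div}v=0,\qquad
\p_tv+v\cdot\nabla v+c\nabla\ell=0 .
\end{equation}
The state of rest is $V=0$. For radial flows, $r=|x|$, $v=ux/r$ and
\begin{gather*}
w=u+\ell,\qquad z=u-\ell,\qquad h=u/r,\qquad P=w_r-h,\qquad Q=h-z_r,\\
L=\p_t+(u+c)\p_r,\qquad \Lb=\p_t+(u-c)\p_r .
\end{gather*}
Integral curves of $L$ and $\Lb$ are called outgoing and incoming characteristics. We write
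$f\lesssim g$ for $f\le Cg$, and $f\sim g$ if also $g\lesssim f$.

\section{Some preliminaries}\label{s2}

\begin{lemma}\label{zorn}
Every development is contained in a maximal one.
\end{lemma}

\begin{proof}
Consider the union of a chain of developments, and follow a past inextendible causal
curve backward from a point of one member $\mathcal D$. Its maximal initial part in
$\mathcal D$ is past inextendible in $\mathcal D$, so it reaches $t=0$. Hence the union is
a development, and Zorn's lemma applies.
\end{proof}

The next lemma is a form of Cauchy stability.

\begin{lemma}\label{stab}
Let $V$ be a smooth solution on a relatively open set
$\mathcal N\subset[0,\infty)\times\R^d$, equal on $\mathcal N\cap\{t=0\}$ to a datum
$V_0\in\mathcal X$. Let $q_\pm\in\mathcal N$. Suppose that a compact set
$\mathcal K\subset\mathcal N$ contains all causal curves in $\mathcal N$ with future
endpoint $q_+$ or $q_-$. Then every $V_0'\in\mathcal X$ sufficiently close to $V_0$ in
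$H^3$ has a development containing $q_\pm$, whose values there tend to $V(q_\pm)$ as
$V_0'\to V_0$.
\end{lemma}

\begin{proof}
Choose relatively open sets with
$\mathcal K\subset\mathcal N_2\Subset\mathcal N_1\Subset\mathcal N$, and
$\psi\in C_c^\infty(\mathcal N;[0,1])$ with $\psi=1$ on $\mathcal N_1$. Let
$\operatorname{supp}\psi\subset\{t<T_1\}$. The function $\psi V$ solves \eqref{sym} with
a smooth, compactly supported force which vanishes on $\mathcal N_1$. Let $V'$ solve the
same forced system with data $\psi(0,\cdot)V_0'$. We have $3>d/2+1$, so the classical
theory of symmetric hyperbolic systems \cite{Kato} applies. For $V_0'$ close to $V_0$, the
solution $V'$ is smooth on $[0,T_1]\times\R^d$, and $V'\to\psi V$ uniformly as
$V_0'\to V_0$.

Let $\mathcal D'$ be the set of points $q$ such that every $V'$-causal curve with future
endpoint $q$ lies in $\mathcal N_2$. These curves are uniformly Lipschitz, and uniform
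limits of causal curves are causal. By the Arzel\`a--Ascoli theorem, $\mathcal D'$ is
relatively open. It contains $q_\pm$ if $V_0'$ is close to $V_0$. Indeed, otherwise we
would obtain in the limit a $V$-causal curve from a point of $\p\mathcal N_2$ to $q_+$ or
$q_-$, contrary to the choice of $\mathcal K$. By definition, $\mathcal D'$ contains the
$V'$-causal past of each of its points.

Let $V''$ be the solution of \eqref{sym} with data $V_0'$ on a slab $\{t<t_1\}$. By finite
speed of propagation, $V''=V'$ on $\mathcal N_2\cap\{t<t_1\}$ if $t_1$ is small. The two
solutions together define a development on $\mathcal D'\cup\{t<t_1\}$.
\end{proof}

We turn to radial flows. Let $b>0$ be a label for the outgoing characteristics, so that
$Lb=0$, and suppose that $b_r<0$. The corresponding inverse foliation density is
\[
\mu=-b/b_r .
\]

\begin{lemma}\label{ident}
Put $\nu=1+\kappa+m\alpha/2$ and $A_\pm=\big((d+1)c\pm(1-d\alpha)u\big)/(2r)$. A smooth
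radial solution satisfies
\begin{gather}
Lw=-mch,\qquad \Lb z=mch,\qquad \Lb u=-c(h+P),\label{wz}\\
LP=-\kappa P^2+\kappa'PQ-\Big(\nu h+\frac{mc}{2r}\Big)P+A_+Q,\label{P}\\
-\Lb Q=-\kappa Q^2+\kappa'PQ+\Big(\nu h-\frac{mc}{2r}\Big)Q+A_-P,\label{Q}\\
L\log(\rho^{\kappa'}\mu)=\kappa P+(\kappa-m\kappa')h,\label{mu}\\
L(r^{m/2}P\mu)=\Big(\frac m2+1-\nu\Big)h\,r^{m/2}P\mu+r^{m/2}A_+Q\mu .\label{Pmu}
\end{gather}
\end{lemma}

\begin{proof}
The identities \eqref{wz} and $Lu=cz_r$ are the radial form of \eqref{sym}. They give
$Lh=-h^2-cQ/r$ and $\Lb h=-h^2-cP/r$. Moreover,
\begin{gather*}
(u+c)_r=h+\kappa P-\kappa'Q,\qquad (u-c)_r=h+\kappa'P-\kappa Q,\\
(ch)_r=\frac\alpha2h(P+Q)+\frac c{2r}(P-Q).
\end{gather*}
Insert these in $Lw_r=-(u+c)_rw_r-m(ch)_r$ and $\Lb z_r=-(u-c)_rz_r+m(ch)_r$ to obtain
\eqref{P} and \eqref{Q}. Finally, $L\mu=(u+c)_r\mu$, $L\log\rho=-mh-z_r$ and
$L\log r=h+c/r$. These imply \eqref{mu} and \eqref{Pmu}.
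\end{proof}

\section{The solution near the center}\label{s3}

\begin{lemma}\label{core}
There is $\delta\in(0,1/4)$ with the following property. For every small $\zeta>0$, the
system \eqref{sym} has a smooth radial solution $\bar V$ on
$\{t\ge1/2,\ |x|\le2\delta t\}$ such that
\[
|\nabla_{t,x}^k\bar V|\le C_k\zeta t^{-\beta-k}\qquad(k\ge0).
\]
For $r>0$ this solution satisfies
\[
u>0,\qquad z<0,\qquad h_r>0,\qquad P\sim Q\sim\zeta rt^{-\beta-2}.
\]
\end{lemma}

\begin{proof}
Near the state of rest, $(\rho,u)$ is an analytic function of $M=\rho u$ and
$B=\frac12u^2+\int_1^\rho s^{\gamma-2}ds$. We solve the radial equations in the form
\begin{equation}\label{CK}
B_r=-u_t,\qquad M_r+\frac mrM=-\rho_t,\qquad (B,M)|_{r=0}=(\zeta t^{-\beta},0)
\end{equation}
by a power series in $(r,t-1,\zeta)$. The coefficients are uniquely determined. Their
recursion is that of the Cauchy--Kovalevskaya theorem, except that the coefficient of $r^j$
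in $M$ is found by dividing by $j+m$ instead of $j$. The usual majorants therefore prove
convergence near $(r,t,\zeta)=(0,1,0)$.

By uniqueness of the series, the solution vanishes for $\zeta=0$, $B$ is even in $r$, and
$M$ is odd in $r$. Thus $\bar V$ is smooth in $x$. Uniqueness also gives
\[
(B,M)(t,r;\zeta)=(B,M)(1,r/t;\zeta t^{-\beta}).
\]
This formula extends the solution to the whole cone and proves the derivative bounds.

The terms linear in $\zeta$ solve the acoustic equations. With $f=t^{-\beta}$, they are
\[
\ell=\zeta\Big(f+\frac{f''}{2d}r^2+\cdots\Big),\qquad
u=-\zeta\Big(\frac{f'}dr+\frac{f'''}{2d(d+2)}r^3+\cdots\Big).
\]
Since $f,-f',f'',-f'''$ are positive, the analytic functions $\ell/\zeta$, $h/\zeta$,
$\ell_r/(\zeta r)$ and $h_r/(\zeta r)$ are positive at $(r,t,\zeta)=(0,1,0)$. As
$P=\ell_r+rh_r$ and $Q=\ell_r-rh_r$, the remaining assertions follow by scaling if
$\delta$ and $\zeta$ are small.
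\end{proof}

\section{A global expanding flow of large amplitude}\label{s4}

Fix $\delta$ as in Lemma \ref{core}. In this section, constants do not depend on the small
parameters $\zeta$ and $\eta$. Set
\[
U=\frac5{2(1-\alpha)},\qquad c_*=1+\alpha U,\qquad n_0=3+12c_* .
\]
Here we use $\gamma<3$. Note that
\begin{equation}\label{U}
U-c_*=\frac32,\qquad \frac U{c_*}=\frac5{2+3\alpha}<3 .
\end{equation}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on
$[1,\infty)$. Define
\begin{gather*}
\Gamma=\{t\ge1,\ r=\delta t\},\qquad I=\{t=1,\ \delta\le r\le\delta+n_0\eta\},\\
u_1(r)=\bar u(1,r)+U\,\frac r\delta\,\chi\Big(\frac{r-\delta}\eta\Big).
\end{gather*}
By Lemma \ref{core}, $(u_1/r)'>0$ on $I$.

\begin{proposition}\label{global}
For small $\zeta,\eta>0$ there is a smooth radial solution $V$ on
$\{t\ge1,\ r\le r_+(t)\}$, where $r=r_+(t)$ is the outgoing characteristic through
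$(1,\delta+n_0\eta)$, such that $V=\bar V$ for $r\le\delta t$ and $u=u_1$ on $I$. In
\[
\Omega=\{t\ge1,\ \delta t\le r\le r_+(t)\}
\]
it satisfies
\begin{equation}\label{signs}
0<u<\ell\le C,\qquad A_\pm>0,\qquad P>0,\qquad 0<Q\le C\big(t^{-\beta-1}+u/t\big).
\end{equation}
Moreover, $|z|\le C(\zeta+\eta)$ on $I$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} The problem in the mass coordinate.

The particle path of $\bar V$ through $(1,\delta)$ stays in $\{r\le\delta t\}$. Let $y$ be
the mass coordinate which vanishes on it, so that $dy=\rho r^m(dr-u\,dt)$. In the variables
$(t,y)$ we have $L=\p_t+\Theta\p_y$ and $\Lb=\p_t-\Theta\p_y$, where $\Theta=\rho cr^m$. We
regard $y\ge0$ as the evolution variable and solve, for $t\ge1$,
\begin{equation}\label{mass}
w_y+\frac{w_t}\Theta=-\frac{mu}{\rho r^{m+1}},\qquad
z_y-\frac{z_t}\Theta=-\frac{mu}{\rho r^{m+1}},\qquad
r_y-\frac{r_t}\Theta=\frac{c-u}\Theta .
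\end{equation}
The data on $y=0$ are those of $\bar V$. The boundary $t=1$ is noncharacteristic and only
$w$ enters through it. There we impose $w=2u_1(r)-z$. All compatibility conditions hold,
because $u_1=\bar u(1,\cdot)$ near $r=\delta$. Once $r(1,y)$ has reached
$\delta+n_0\eta$, we continue only in the domain of determinacy, whose boundary is an
outgoing characteristic.

By the classical theory in one space variable \cite{LY}, this problem has a unique local
smooth solution. It continues as long as its $C^1$ norm is bounded and $\rho,r$ stay
bounded and away from zero. The quantity $f=r_t-u$ vanishes for $y=0$ and satisfies
\[
f_y-(f/\Theta)_t=-\frac{m}{\rho r^{m+1}}f .
\]
Hence $r_t=u$ and $r_y=1/(\rho r^m)$, and we obtain a radial solution of \eqref{sym}. By
uniqueness it equals $\bar V$ for $r\le\delta t$.

\textbf{Step 2.} Propagation of the signs.

Each point has a compact domain of dependence for \eqref{mass}. By continuity in $y$, it
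suffices to assume $u,P,Q\ge0$ and to deduce the strict inequalities.

From a point with $r\ge\delta t$, follow $\Lb$ forward in time. Since $y$ decreases, this
arc reaches $\Gamma$. By \eqref{wz}, $u$ is nonincreasing and $z$ is nondecreasing on it.
Lemma \ref{core} gives $u>0>z$ at the starting point. Thus $\ell>u$, $\rho>1$ and
$c\ge1+\alpha u$. Integrating the last identity in \eqref{wz}, we also find
\begin{equation}\label{intP}
\int_{\rm arc}(h+P)\,dt\le u,
\end{equation}
where the right side is evaluated at the starting point.

If the arc starts on $I$, then $u\le2U$ along it. The second equation in \eqref{mass} gives
$|z|\le C(\zeta+y)$ on $I$. So $\rho\le C$ and $r_y\ge1/C$ on $I$ as long as $y\le1$. It
follows that $y\le C\eta$, and hence $|z|\le C(\zeta+\eta)$, on all of $I$.

Every outgoing characteristic starts on $\Gamma\cup I$, and $Lw\le0$. Therefore
\[
2u<w\le2U+C(\zeta+\eta).
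\]
By \eqref{U}, $u/c\le u/(1+\alpha u)<3$ for small $\zeta,\eta$. This gives $A_->0$, while
$A_+>0$ follows from $c>\alpha u$. Now \eqref{Q}, integrated from $\Gamma$, shows that
$Q>0$. On $I$ we have $P=Q+2rh_r>0$, and $P>0$ on $\Gamma$. Hence $P>0$ everywhere by
\eqref{P}.

\textbf{Step 3.} Gradient bounds.

By \eqref{Q}, we have $-\Lb Q\le C(h+P)Q+CP/r$. On the incoming arc from a point at time
$t$ we have $r\ge\delta t$. Gronwall's inequality, \eqref{intP} and Lemma \ref{core} give
the upper bound for $Q$ in \eqref{signs}. Then $LP\le C(P+1)$ by \eqref{P}. On a bounded
interval of $y$, only a bounded time elapses along $L$, so $P$ is bounded there for fixed
$\eta$. This controls the $C^1$ norm in \eqref{mass}, and the solution exists for all $y$.
Finally, $y\lesssim r^d\lesssim t^d$, so the outer characteristic exists for all $t\ge1$.
\end{proof}

\section{Estimates of $\mu$ and of the higher-order derivatives}\label{s5}

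In this section $\zeta$ and $\eta$ are fixed, and constants may depend on them. In
$\Omega$ we have $r\sim t$. Choose a smooth label $b\ge1$ on $\Omega$, with $Lb=0$ and
$b_r<0$, such that $b=t-r$ on $\Gamma$ for large $t$. The characteristic with label $b$
starts on $\Gamma\cup I$ at a time $t_b\sim b$. Since $L(t-r)\le0$,
\begin{equation}\label{label}
b\lesssim t,\qquad t-r\le b+C\qquad\text{in }\Omega .
\end{equation}
The expected amplitude $a$ and length scale $\Lambda$ of the wave are
\[
a=t^{-m/2}b^{-3/4},\qquad \Lambda=b+\tau b^{-3/4},\qquad\text{where}\quad
\tau=\tau(t)=1+\int_1^ts^{-m/2}ds .
\]

\subsection{Lower-order estimates}

\begin{lemma}\label{interior}
Let $\theta<1$ and $k\ge0$. For large $t$ and $\delta t\le r\le\theta t$,
\[
|\nabla_{t,r}^k(w,z)|\lesssim t^{-\beta-k},\qquad
|\nabla_{t,r}^k(b-t+r)|\lesssim t^{1-\beta-k}.
\]
\end{lemma}

\begin{proof}
For large $s$, the function $(w,z)(st,sr)$ solves the radial equations. Its Cauchy data on
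the noncharacteristic segment $\{r=\delta t,\ (1-\theta)/2\le t\le3\}$ are
$O(s^{-\beta})$ in every $C^k$. Take $r-\delta t$ as the evolution variable. By the
standard estimates for small solutions on a bounded region, the solution is
$O(s^{-\beta})$ in every $C^k$ on the part $r\ge\delta t$ of the domain of determinacy.
This set contains $\{t=1,\ \delta\le r\le\theta\}$, which proves the first estimate. The
second follows from $L(b-t+r)=u+c-1$ and the vanishing of $b-t+r$ on $\Gamma$.
\end{proof}

\begin{lemma}\label{rough}
There is $\vartheta\in(0,1/2]$ such that, with $\sigma=(b/t)^\vartheta$,
\[
w\lesssim t^{-\vartheta}\le\sigma,\qquad |r-t|\lesssim t\sigma\qquad\text{in }\Omega .
\]
\end{lemma}

\begin{proof}
By \eqref{wz}, $\Lb(z+mu)=-mcP\le0$. Comparison with the value on $\Gamma$ gives
$z+mu\ge-Ct^{-\beta}$, that is, $w\le(m+2)u+Ct^{-\beta}$. Hence, for small $\vartheta>0$,
\[
Lw=-\frac{mcu}r\le-\frac\vartheta tw+Ct^{-\beta-1}.
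\]
Since $w\lesssim t^{-\beta}$ on $\Gamma\cup I$, the function $t^\vartheta w$ is bounded.
Finally, $0\le L(r-t)\le w$ gives $|r-t|\lesssim b+t^{1-\vartheta}\lesssim t\sigma$.
\end{proof}

\begin{lemma}\label{lower}
We have $\mu\gtrsim\Lambda$ in $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{wz}, $\int h\,dt$ is uniformly bounded along outgoing characteristics. On
$\Gamma\cup I$ we have $\mu\sim b$ and $r^{m/2}P\mu\gtrsim b^{m/2-\beta}=b^{-3/4}$, by
Lemma \ref{core} and the positivity of $P$ on $I$. The last term in \eqref{Pmu} is
positive, so $P\mu\gtrsim a$ in $\Omega$. Integrating \eqref{mu}, we obtain
\[\mu\gtrsim b+\int_{t_b}^tP\mu\,dt'\gtrsim b+b^{-3/4}\big(\tau(t)-\tau(t_b)\big).
\]
Since $b^{-3/4}\tau(t_b)\lesssim b$, the lemma follows.
\end{proof}

\subsection{Estimates of all orders}

We use the coordinates $(t,b)$ and the commuting vector fields
\[
D=t\p_t=tL,\qquad E=b\p_b=-\mu\p_r .
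\]
Call a function a \emph{symbol} if it and all its derivatives with respect to $D$ and $E$
are bounded on $\Omega$. By \eqref{label} and $\tau\lesssim t^{1/2}$, the functions
\[
\sigma,\qquad a/\sigma,\qquad \Lambda/(t\sigma),\qquad D\Lambda/\Lambda,\qquad
E\Lambda/\Lambda
\]
are symbols. Define $W,Z,R$ by
\[
w=aW,\qquad z=a\sigma Z,\qquad r=t+\Lambda R .
\]
Then $\mu=-E(\Lambda R)$. Since $D\Lambda=ta$, the equations for $Lw$, $Lr$ and $\Lb z$
become
\begin{gather}
DW=\frac m2\Big(W-\frac{ct}r(W+\sigma Z)\Big)=\sigma F_1,\label{W}\\
D(\Lambda R)=(D\Lambda)(\kappa W+\kappa'\sigma Z),\label{R}\\
EZ-\omega Z=gG,\qquad \omega=\frac34-\vartheta,\qquad g=\frac\mu{2ct\sigma},\qquad
G=F_2-\sigma DZ,\label{Z}
\end{gather}
where
\[
F_2=\Big(\frac m2+\vartheta\Big)\sigma Z+\frac{mct}{2r}(W+\sigma Z).
\]
We have $c=1+\frac\alpha2a(W-\sigma Z)$ and $r/t=1+\Lambda R/t$. Thus $F_1$ is a
polynomial in $W,Z,R,t/r$ whose coefficients are symbols. Also,
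\begin{equation}\label{g}
g=c^{-1}(s_1ER+s_2R)
\end{equation}
for symbols $s_1,s_2$.

\begin{proposition}\label{symbol}
The functions $W$, $Z$ and $R$ are symbols.
\end{proposition}

\begin{proof}
Let $K$ be large. For $t\le Kb$ and large $b$, Lemma \ref{interior} and continuity along
$L$ show that $r\le(1-\frac1{2K})t$. By that lemma and compactness, each derivative of
$W,Z,R$ is bounded on $\Omega\cap\{t\le Kb\}$ by a constant $C_K$. Constants written $C$
will be independent of $K$.

In the remaining region $\{t\ge Kb\}$ we have
\[
\sigma\le K^{-\vartheta},\qquad \int_{Kb}^\infty\sigma\,\frac{dt}t=K^{-\vartheta}/\vartheta .
\]
We take all suprema over the points of this region whose incoming characteristic reaches
$\Gamma$ by a fixed time $s$. This set is bounded, so the suprema are finite. Following
$L$ backward or $\Lb$ forward, one leaves it only through $t=Kb$. Our bounds will be
independent of $s$.

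\textbf{Step 1.} Order zero.

Put $\sA=\sup|W|$ and $\sB=\sup|Z|$. Lemma \ref{rough} gives $|1-ct/r|\lesssim\sigma$.
Hence \eqref{W} yields
\begin{equation}\label{A}
\sA\le C_K+CK^{-\vartheta}(\sA+\sB).
\end{equation}
Consider the incoming arc from $(t,b)$ to the boundary $t=Kb$, and mark its running point
by primes. On it $u<c$, by Lemma \ref{rough}. So $r'$ decreases, $t'\sim t$, and
$\xi=t'-r'$ increases at a rate at least $1$. We have $-Ct\sigma\le\xi\le Ct$, and
$b'\ge\max(b,\xi-C)$ by \eqref{label}. Therefore
\[
\int(b')^{-3/4}dt'\lesssim b^{-3/4}t\sigma+t^{1/4}\lesssim b^{-3/4}t\sigma .
\]
Since $|\Lb z|\lesssim w/t$, the change of $z$ along the arc is at most $C\sA a\sigma$.
The weight $a\sigma$ decreases along the arc, so $\sB\le C_K+C\sA$. With \eqref{A}, this
bounds $W$ and $Z$ if $K$ is large. Integration of \eqref{R} then bounds $R$.

By \eqref{signs} we now have $h+Q\lesssim a/t$. Thus $Lz=mch+2c(h-Q)=O(a/t)$, and
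\begin{equation}\label{DZ}
|\sigma DZ|+|G|+|Dc|\lesssim1 .
\end{equation}

\textbf{Step 2.} Order $k\ge1$.

Assume that all derivatives of order less than $k$ are bounded on $\Omega$. By \eqref{W}
and \eqref{R}, so are the derivatives of $W$ and $R$ of order $k$ which contain a factor
$D$. Put
\[
\sA=\sup\big(|E^kW|+|E^kR|\big),\qquad \sB=\max_{i+j=k}\sup|D^iE^jZ| .
\]
Applying $E^k$ to \eqref{W} and \eqref{R}, we find
\[
|DE^kW|\le C\sigma(1+\sA+\sB),\qquad
|DE^k(\Lambda R)|\le C(D\Lambda)\big(1+|E^kW|+\sigma\sB\big).
\]
As $E^k(\Lambda R)=\Lambda E^kR+O(\Lambda)$, integration gives \eqref{A} again.

To estimate $Z$, we record the following consequences of \eqref{R}, \eqref{g} and
\eqref{DZ}.
\begin{itemize}
\item[(a)] The derivatives of $g$ of order at most $k-2$ are bounded, and those of order
$k-1$ are $O(1+\sA)$. For $i\ge1$, \eqref{R} expresses $D^iER$ through derivatives of
$W,R,\sigma Z$ of order at most $i$. Hence $D^ig$ is bounded for $1\le i<k$, and
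$D^kg=O(1+\sA+\sigma\sB)$.
\item[(b)] The function $G$ and its derivatives of order at most $k-2$ are bounded. Those
of order $k-1$ are $O(1+\sigma\sB)$. Moreover,
$D^kG+\sigma D^{k+1}Z=O(1+\sigma|D^kZ|)$, and this is $O(1)$ if $k=1$.
\end{itemize}
Differentiate \eqref{Z} $k-1$ times. In each product arising from $gG$, one factor is
bounded. So every derivative of $Z$ of order $k$ containing a factor $E$ is
$O(1+\sA+\sigma\sB)$.

It remains to treat $D^kZ$. Let $Y=E+\sigma gD=\frac\mu{2c}\Lb$. Applying $D^k$ to
\eqref{Z} gives
\[
(Y-\omega)D^kZ=\sum_{i=1}^k\binom kiD^ig\,D^{k-i}G+g\big(D^kG+\sigma D^{k+1}Z\big)
=O(1+\sA+\sigma\sB),
\]
again by (a) and (b). We have $Y\log b=1$ and $\omega\ge1/4$. Multiply by $b^{-\omega}$
and integrate along the incoming arc. Together with the preceding paragraph, this gives
\[
\sB\le C_K+C\big(1+\sA+K^{-\vartheta}\sB\big).
\]
Combining this with \eqref{A}, and taking $K$ large in terms of $k$, we bound $\sA$ and
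$\sB$. This completes the induction.
\end{proof}

\begin{corollary}\label{norms}
For $T\ge1$ put $\lambda=\tau(T)^{4/7}$. Then, for every $k\ge0$,
\[
\int_{|x|\le r_+(T)}|\nabla_x^kV(T,x)|^2dx\le C_k\,\tau(T)\,\lambda^{-2k}.
\]
\end{corollary}

\begin{proof}
By Lemma \ref{lower} and Proposition \ref{symbol}, both $\mu/\Lambda$ and $\Lambda/\mu$
are symbols. Since $\p_r=-\mu^{-1}E$ and $\Lambda\lesssim r$, we obtain
$|\nabla_x^kV|\lesssim a\Lambda^{-k}$ in $\Omega$. At time $T$ we have
$\Lambda\ge\lambda$, because $b\le\lambda$ implies $\tau b^{-3/4}\ge\lambda$. Also
$|dr|=\mu\,db/b$. Hence $\Omega$ contributes at most
\[
C_k\lambda^{-2k}\int_1^\infty b^{-3/2}\big(b+\tau b^{-3/4}\big)\frac{db}b
\le C_k\tau\lambda^{-2k}.
\]
By Lemma \ref{core}, the ball $|x|\le\delta T$ contributes $O(T^{-1/2-2k})$. This is
also within the stated bound, since $\lambda\lesssim T$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

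\textbf{Step 1.} Two continuations below $t=1$.

In this step, constants are independent of $\zeta$ and $\eta$. On the segment
$J=\{t=1,\ \delta+\eta<r<\delta+n_0\eta\}$, Proposition \ref{global} gives
\[
u=U+O(\zeta+\eta),\qquad \ell=U+O(\zeta+\eta),\qquad |u_r|+|z_r|\le C .
\]
Solve the radial equations backward in time from $J$. The local existence time has a lower
bound independent of $\eta$. For small $\eta$ we therefore obtain a smooth solution
$\widehat V$ on the whole characteristic triangle $\Delta$ determined by $J$, which has
height $O(\eta)$. We include the base $J$ in $\Delta$, but not the two sides. In $\Delta$,
\[
u-c=\tfrac32+O(\zeta+\eta),\qquad u+c=\tfrac32+2c_*+O(\zeta+\eta).
\]
At time $t_*=1-6\eta$, the sides of $\Delta$ are thus at $\delta-8\eta$ and
$\delta-6\eta$, up to $O(\eta(\zeta+\eta))$. Hence $(t_*,r_*)\in\Delta$, where
$r_*=\delta-7\eta$. Since $\rho\ge1+\ell$ and $U\ge5/2$, the density of $\widehat V$ at
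this point exceeds $3$. The density of $\bar V$ is less than $2$.

For $T>1$, define a solution on the disjoint union $\mathcal N$ of three sets by
\[
\widetilde V=
\begin{cases}
V&\text{on }\{1<t\le T,\ |x|<r_+(t)\},\\
\widehat V&\text{on }\{(t,|x|)\in\Delta,\ x_1>0\},\\
\bar V&\text{on }\{1/2<t\le1,\ |x|<\delta,\ x_1<0\}.
\end{cases}
\]
The set $\mathcal N$ is relatively open in $\{t\le T\}$. The pieces have matching traces on
the noncharacteristic surface $t=1$, so $\widetilde V$ is smooth.

Let $q_\pm=(t_*,\pm r_*e_1)$, and consider causal curves issuing from these points toward
increasing $t$. Before time $1$ they move by $O(\eta)$, so $|x_1|\ge\delta/2$. Along a
curve from $q_+$, the radius stays between the two characteristics through $(t_*,r_*)$,
which lie in $\Delta$. Along a curve from $q_-$, for $t\le1$,
\[
|x|\le\delta-7\eta+6\eta(1+C\zeta)\le\delta-\eta/2 .
\]
After time $1$, all these curves stay inside an outgoing characteristic cone which lies
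strictly inside $r=r_+(t)$. They are uniformly Lipschitz, so they all lie in one compact
subset of $\mathcal N$. We now fix $\zeta$ and $\eta$ small enough for all of the above.

\medskip
\textbf{Step 2.} Time reversal and dilation.

With $\lambda=\tau(T)^{4/7}$, the function
\[
V^T(t,x)=(\widetilde\ell,-\widetilde v)(T-\lambda t,\lambda x)
\]
solves \eqref{sym} on a relatively open subset $\mathcal N^T$ of
$[0,\infty)\times\R^d$. This transformation preserves causal curves and reverses their
direction. Let $q_\pm^T$ be the points corresponding to $q_\pm$. By Step 1, the causal
curves with future endpoints $q_\pm^T$ lie in a compact subset of $\mathcal N^T$.

The initial values of $V^T$ are radial and are smooth on the closed ball of radius
$R_T=r_+(T)/\lambda\to\infty$. By Corollary \ref{norms},
\[
\|V^T(0,\cdot)\|_{H^k(|x|<R_T)}^2\le C_k\tau\lambda^{-d}=C_k\,\tau(T)^{1-4d/7}.
\]
The right side tends to zero, since $\tau(T)\to\infty$ for $d\le3$ and $4d/7>1$ for
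$d\ge2$.

Extend the radial profiles $\ell$ and $u$ from $[R_T-1,R_T]$ by Seeley's operator
\cite{See}, which is bounded on all $H^k$, and cut them off in $[R_T,R_T+1]$. The bounds
for this extension are independent of $T$. We obtain radial data
$V_0^T\in C_c^\infty(\R^d)$ which tend to zero in every $H^k$. For large $T$, the density
perturbation $\rho-1$ is a smooth function of $\ell$ vanishing at $\ell=0$. So any
sequence of sufficiently large times $T_n\to\infty$ gives data satisfying \eqref{small}.

\medskip
\textbf{Step 3.} Nonuniqueness.

By Lemmas \ref{stab} and \ref{zorn}, every datum sufficiently close to $V_0^T$ in $H^3$
has a maximal development with
\begin{equation}\label{end}
\rho(q_+^T)>3,\qquad \rho(q_-^T)<2 .
\end{equation}
Now rotate $(\mathcal N^T,V^T)$ so that $e_1$ goes to $-e_1$. This leaves $V_0^T$
unchanged. The same lemmas give, for every datum sufficiently close to $V_0^T$, a second
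maximal development, with $\rho(q_+^T)<2$. This proves (i).

Finally, take a maximal development of $V_0^T$ satisfying \eqref{end}, and write
$q_+^T=(t_0,r_0e_1)$. Let $O$ be the set of $e\in\mathbb S^{d-1}$ such that $(t_0,r_0e)$
belongs to this development and $\rho>3$ there. This set is open. It contains $e_1$ but
not $-e_1$. The rotations preserving $O$ therefore form a proper closed subgroup of the
connected group $SO(d)$, and this subgroup has a continuum of cosets. Rotations from
different cosets give different maximal developments of the same radial datum. This
proves (ii). \qed

\end{document}
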